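# Convex hypersurfaces contracting by high powers of curvature become round

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth closed strictly convex hypersurface in $\mathbb R^{n+1}$ contracts to a round point under the flow by any sufficiently high power of the mean curvature, of the scalar curvature, or of any other $\sigma_k$. The threshold for the power depends only on $n$. No pinching or symmetry is assumed. For the flow by $H^\alpha$ with any $\alpha>1$, we prove that the singularity is of Type I and has universally bounded eccentricity.

## 1. Introduction

Let $n\ge2$ and let $E_k=\binom nk^{-1}\sigma_k$ be the normalized $k$-th mean curvature. Consider the flow
$$\partial_tX=-F\nu,\qquad F=E_k^{\alpha/k},\tag{1.1}$$
starting from a smooth closed hypersurface in $\mathbb R^{n+1}$ with positive principal curvatures. The solution stays smooth and strictly convex, and the enclosed bodies $K_t$ shrink to a point $x_*$ at a finite time $T$ [S1, GHL]. The point is *round* if $((1+\alpha)(T-t))^{-1/(1+\alpha)}(\partial K_t-x_*)$ converges smoothly to the unit sphere.

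For speeds built from the Gauss curvature, such as those of Bryan, Ivaki and Scheuer [BIS], self-similar solutions solve an $L_p$-Minkowski problem. The variational structure of that problem controls the shape of the evolving body. For $k<n$ and general $\alpha>1$ no such structure is known, and it is a long-standing question whether the final point is always round.

**Previous results.** Roundness for all initial data was known in the following cases.

- $\alpha=1$: Huisken [H] for $k=1$, and Andrews [A3] for all $k$.
- $k=n$ and $\alpha>n/(n+2)$: the combined work of Andrews [A2], Guan–Ni [GN], Andrews–Guan–Ni [AGN] and Brendle–Choi–Daskalopoulos [BCD].
- $n=2$, $k=1$ and $1\le\alpha\le5$: Schulze and Schnürer [S2].
- $\alpha=k$ with $2\le k\le n-1$: the recent theorem of Luo, Wei, Zhang and Zhou [LWZZ].

For other powers, convergence has required curvature pinching [S2, AS, AM], or axial symmetry together with an upper bound on $\alpha$ [LWW]. The pinching required becomes stronger as $\alpha$ grows. Alessandroni and Sinestrari [AS] conjectured, for $k=2$, that it is unnecessary. Closed strictly convex self-similar solutions with $\alpha\ge1$ are spheres [GLM], but this does not give convergence.

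**New results.** Put $\ell(t)=(T-t)^{1/(1+\alpha)}$.

**Theorem 1.** *There is $\alpha_0(n)$ such that, for all $1\le k\le n-1$ and $\alpha\ge\alpha_0(n)$, every smooth closed strictly convex hypersurface contracts to a round point under (1.1).*

**Theorem 2.** *Let $k=1$ and $\alpha\ge\alpha_->1$. There is $C=C(n,\alpha_-)$ such that every solution satisfies, for $t$ close to $T$,*
$$\operatorname{inrad}K_t\ge \ell/C,\qquad \operatorname{diam}K_t\le\alpha^C\ell,\qquad H\le C/\ell .$$

**Theorem 3.** *If $k=1$ and $1<\alpha\le1+2/n$, the final point is always round.*

Theorem 1 removes the pinching hypothesis from Schulze's theorem, and proves the Alessandroni–Sinestrari conjecture, for all large powers. It is new even for surfaces in $\mathbb R^3$. Theorem 3 is new for $n\geq3$. We do not settle roundness for the remaining bounded range of powers. The constant $\alpha_0(n)$ is not explicit, because one step uses compactness.

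**Method.** A long thin neck can be a nearly self-similar shrinking cylinder. In Section 4 we exclude such necks by a localized lower curvature bound, with constants that grow only *polynomially* in $\alpha$. In Section 6 we prove a higher-dimensional version of Gage's inequality [G], which makes an isoperimetric ratio decrease unless there is a neck *exponentially* long in $\alpha$. For large $\alpha$ the two ranges overlap.

**Conventions.** We write $N=n+1$ and $\gamma=\alpha/k$, and assume $1\le k<n$ and $\alpha\ge\alpha_->k$. Unless stated otherwise, constants $c,C>0$ and the relation $\asymp$ depend only on $n$ and $\alpha_-$. They do not depend on $\alpha$ or on the solution. Standard facts on convex bodies are taken from [Sch].

## 2. Evolution equations and comparison

We parametrize by the normal $u\in S^n$. Let $h$ be the support function, $X=hu+\nabla h$ the position, and $r=\nabla^2h+hI$ the matrix of principal radii. Its eigenvalues are $r_i$, its eigenvectors are $\tau_i$, and $R=\operatorname{tr}r$.

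The flow is $\partial_th=G(r):=-F$, and $G$ is concave. The derivative $G^{ij}$ has eigenvalues $G_i>0$, with $\sum G_ir_i=\alpha F$. Set
$$\Box=\partial_t-G^{ij}\nabla_i\nabla_j,\qquad J=\Box-\textstyle\sum_iG_i .$$
The standard evolution equations (see [AMZ]) give
$$JF=0,\qquad Ju=0,\qquad \Box X=(\alpha-1)Fu,\qquad\nabla_iX=r_i\tau_i,\tag{2.1}$$
$$\Box R=\sum_mG''(\nabla_mr,\nabla_mr)+n(\alpha-1)F-R\sum_iG_i.\tag{2.2}$$

Andrews' Harnack inequality [A1] says that $t^{\alpha/(1+\alpha)}F(u,t)$ is nondecreasing in $t$. Hence
$$F(u,t)\le2F(u,t')\qquad(T/2\le t\le t'<T).\tag{2.3}$$
Integrating in time, with $K_T=\{x_*\}$, gives
$$F(u,t)\le\frac{2\langle X(u,t)-x',u\rangle}{t'-t}\qquad(T/2\le t<t'\le T,\ x'\in K_{t'}).\tag{2.4}$$

**Lemma 2.1.** *The function $\kappa=1/R$ satisfies $J\kappa\ge-n(\alpha-1)F\kappa^2$.*

*Proof.* Let $\sigma(r)=\sigma_k(r^{-1})$. Let $Y$ be a totally symmetric 3-tensor with slices $Y_m$, and put $v_i=\sum_lY_{ill}$. We use the inequality
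$$\sum_m\sigma''(Y_m,Y_m)\ge\frac2R\sum_i|\partial_i\sigma|\,v_i^2\tag{2.5}$$
of [LWZZ, Proposition 3.1]. For completeness we give a proof along their lines.

First let $n=k+1$, so that $\sigma=R/\det r$ and $|\partial_i\sigma|=\sigma(1/r_i-1/R)$. Then
$$\frac{\sigma''(Y_m,Y_m)}{\sigma}\ge(\log\sigma)''(Y_m,Y_m)=\sum_{i,l}\frac{Y_{mil}^2}{r_ir_l}-\frac{v_m^2}{R^2}\ge0 .$$
Sum over $m$ and discard the terms with three distinct indices. With $x=Y_{iii}/r_i$ and $y=\sum_{l\ne i}Y_{ill}/(R-r_i)$, two applications of Cauchy–Schwarz give
$$\frac{Y_{iii}^2}{r_i^2}+\sum_{l\ne i}\Big(\frac1{r_l^2}+\frac2{r_ir_l}\Big)Y_{ill}^2\ \ge\ x^2+\frac{2R-r_i}{r_i}y^2\ \ge\ \frac{2R-r_i}{r_iR^2}v_i^2 .$$
This proves (2.5) when $n=k+1$.

In general $(n-k)\sigma=\sum_{|U|=k+1}\sigma_U$, where $\sigma_U=\sigma_k((r^{-1})_U)$ and the subscript denotes a principal submatrix. The inverse of $(r^{-1})_U$ is a Schur complement. Expand it to second order at a diagonal $r$, apply the first case for $m\in U$, and use convexity for $m\notin U$. This gives
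$$\sum_m\sigma_U''(Y_m,Y_m)\ge2\sum_{i\in U}|\partial_i\sigma_U|\Big(\frac{(\sum_{l\in U}Y_{ill})^2}{\sum_{l\in U}r_l}+\sum_{l\notin U}\frac{Y_{ill}^2}{r_l}\Big).$$
The bracket is at least $v_i^2/R$, so (2.5) follows by summing over $U$.

Since $\gamma\ge1$, (2.5) also holds with $\sigma^\gamma$ in place of $\sigma$. Taking $Y=\nabla r$ bounds the first term of (2.2) above by $-2R^{-1}G^{ij}\nabla_iR\nabla_jR$. The lemma follows by the chain rule. ∎

**Lemma 2.2.** *Let $Z\subset\mathbb R^N$ be closed and let $\Omega=\{(u,t):X(u,t)\in Z,\ t_0\le t\le t_1\}$. Let $B$ be smooth, with $B\ge0$ and $JB\ge0$ on $\Omega$, and $B\ge F$ where $X\in\partial Z$. Suppose $F\le m(t)$ on $\Omega$, with $m$ continuous, and $FR\le w_0$ at time $t_0$. Then on $\Omega$,*
$$F\le B+w\kappa,\qquad w(t)=w_0+n(\alpha-1)\int_{t_0}^tm^2 .$$

*Proof.* Put $w_\epsilon=w+\epsilon(1+t-t_0)$ and $\phi=(F-B)/w_\epsilon$. Then $\phi<\kappa$ at time $t_0$ and where $X\in\partial Z$. At a first point where $\phi=\kappa$,
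$$-\phi\, w_\epsilon'/w_\epsilon\ge J\phi\ge J\kappa\ge-n(\alpha-1)F\phi^2 .$$
So $w_\epsilon'\le n(\alpha-1)F^2$, a contradiction. Let $\epsilon\to0$. ∎

Taking $Z=\mathbb R^N$ and $B=0$, we see that $W(t)=\max FR$ satisfies
$$W(t)\le W(t_0)+n(\alpha-1)\int_{t_0}^t\max F^2.\tag{2.6}$$

**Lemma 2.3.** *If the ratio of circumradius to inradius of $K_t$ tends to $1$, then the final point is round.*

*Proof.* Here constants may depend on $\alpha$ and on the solution. By comparison with spheres, $((1+\alpha)(T-t))^{1/(1+\alpha)}$ lies between the two radii. Evolving the circumscribed sphere until time $T$ shows that $x_*$ is within $o(\ell)$ of its centre. So the rescaled support functions converge uniformly to $1$.

Now (2.4) gives $F\le C\ell^{-\alpha}$. Integrating (2.3) over $[2t-T,t]$ gives $F\ge c\ell^{-\alpha}$. By (2.6), $W\le C\ell^{1-\alpha}$, so $r_i\le C\ell$. The upper bound on $F$ then gives $r_i\ge c\ell$. The rescaled equation is therefore uniformly parabolic and concave. The Evans–Krylov and Schauder estimates give smooth convergence. ∎

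## 3. The lifetime of a convex body

For a convex body $K$ we use coordinates in which its John ellipsoid is
$$\mathcal E=\Big\{\sum x_i^2/a_i^2\le1\Big\},\qquad a_1\le\dots\le a_N .$$
Thus $\mathcal E\subset K\subset N\mathcal E$. Put $\rho=(a_1\cdots a_k)^{1/k}$.

**Lemma 3.1.** *Let $K'\supset\mathcal E$ be smooth and strictly convex. Suppose $\Sigma=K'\cap\operatorname{span}(e_1,\dots,e_{k+1})$ lies in the box $\{|x_i|\le ba_i\}$. Then there is $X\in\partial K'$ with $|X|\le Ca_{k+1}$ and $F(X)\ge(c/\rho)^\alpha$, where $c,C$ depend on $n$ and $b$.*

*Proof.* Consider the part of $\partial\Sigma$ whose normal has $e_{k+1}$-component at least $1/2$. Its area is at most $2(2b\rho)^k$, and its Gauss image is a fixed cap. So $\partial\Sigma$ has Gauss curvature at least $c\rho^{-k}$ at some point $X$.

Write the normal of $K'$ at $X$ as $u'+u''$, with $u'$ in the span of $\Sigma$ and $u''$ orthogonal to it. Then
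$$a_{k+1}|u''|\le h_{\mathcal E}(u)\le\langle X,u\rangle\le Ca_{k+1}|u'|,$$
so $|u'|\ge c$. On $T_X\partial\Sigma$, the second fundamental form of $\partial K'$ is $|u'|$ times that of $\partial\Sigma$. Hence $E_k(X)\ge c\rho^{-k}$. ∎

**Lemma 3.2.** *For $t\ge T/2$, the John axes of $K_t$ satisfy*
$$c^\alpha\rho^\alpha a_{k+1}\le T-t\le C^\alpha\rho^\alpha a_{k+1}.\tag{3.1}$$
*In particular $\rho\le C\ell$ and $a_{k+1}\ge c\ell$.*

*Proof.* At the point given by Lemma 3.1 for $K'=K_t$,
$$\langle X-x_*,u\rangle\le h(u)+h(-u)\le(1+N)h(u)\le Ca_{k+1}.$$
So (2.4) gives the upper bound.

For the lower bound we build an inner barrier. Let $t_i(u)=|(u_i,\dots,u_N)|$ and $p=2-k/\alpha\in(1,2)$. Define
$$\psi=3t_k+t_k^{1-p}t_{k+1}^p,\qquad \tilde h=\frac1{3(k+3)}\Big(\sum_{i<k}a_it_i+a_k\psi\Big)+b\,t_{k+1}.$$
Since $a_it_i\le h_{\mathcal E}$, we have $ca_1\le\tilde h<h_{\mathcal E}$ on $S^n$ for $0<b\le a_{k+1}/2$.

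On the unit sphere of $\operatorname{span}(e_k,\dots,e_N)$ we have $\psi=3+\sin^p\vartheta$, where $\vartheta$ is the angle to $e_k$. Its radii $\psi''+\psi$ and $\psi'\cot\vartheta+\psi$ are at least $(p-1)\sin^{p-2}\vartheta$. Thus $\psi$ is convex. At points of $S^n$ with $t_{k+1}>0$, its Hessian has $N-k$ eigenvalues at least $(p-1)t_{k+1}^{p-2}$. At the same points, the Hessian of $t_i$ has $N-i$ eigenvalues at least $1$.

By min-max, the increasingly ordered radii of $\tilde h$ satisfy $\tilde r_i\ge ca_i$ for $i<k$ and $\tilde r_k\ge ca_kt_{k+1}^{-k/\alpha}$. Therefore $F(\tilde r)\le v\,t_{k+1}$, where $v=(C/\rho)^\alpha$.

Starting at time $t$, let $b$ decrease from $a_{k+1}/2$ at speed $2v$. Suppose $h$ touches $\tilde h$ for the first time while $b>0$. The contact point has $t_{k+1}>0$, because the convex function $\tilde h$ is not differentiable where $t_{k+1}=0$. There $r\ge\tilde r$, so $\partial_t(h-\tilde h)\ge v\,t_{k+1}>0$, which is impossible. Hence $T-t\ge a_{k+1}/(4v)$. ∎

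## 4. Excluding long necks

Fix $t_*\in[T/2,T)$, $C_0\ge1$ and $\omega<1/2$. Given $t>t_*$, rescale the flow parabolically by the spatial factor $1/\ell(t)$. Let $K(s)$ be the rescaled body when the remaining lifetime is $s$. Thus $K(1)$ corresponds to $K_t$, and $K(s_*)$ corresponds to $K_{t_*}$, where $s_*=(T-t_*)/(T-t)$. We use the John coordinates of $K(1)$.

Call $t$ *controlled* if
$$K(s)\subset C_0s^{C_0/\alpha}\mathcal E,\qquad\operatorname{diam}K(s)\le C_0a_Ns^\omega\qquad(1\le s\le s_*).\tag{4.1}$$
In this section constants may also depend on $C_0$ and $\omega$.

**Proposition 4.1.** *At every controlled time sufficiently close to $T$, we have $a_N\le\alpha^Ca_{k+1}$. If $k=1$, then also $a_N\le\alpha^Ca_1$.*

*Proof.* As $t\to T$ we have $s_*\to\infty$. Rescaling multiplies $W$ by $\ell(t)^{\alpha-1}$, so the rescaled value $W(s_*)$ tends to $0$. By (2.4), (4.1) and (2.6),
$$F\le2C_0a_Ns^{\omega-1},\qquad W(s)\le o(1)+C\alpha a_N^2s^{2\omega-1}.\tag{4.2}$$

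**Claim.** Fix $\Gamma\ge1$ and $k+1\le j\le n$. At sufficiently late controlled times, $a_N\le\Gamma a_{j+1}$ implies $a_{j+1}\le(\alpha\Gamma)^Ca_j$.

The first assertion follows from the Claim by downward induction, starting from $j=n$ and $\Gamma=1$.

*Step 1: choice of scales.* Write $x=(y,z)\in\mathbb R^j\times\mathbb R^{N-j}$, let $\Pi$ be the projection onto the first factor, and put $\Lambda=a_{j+1}/2$. By Lemma 3.2, $\Lambda\ge c$.

Let $S_1=(2C_1)^\alpha$, where $C_1\geq1$ is the constant in Step 4. That constant will not depend on the choices made here. Put $S=\lambda^\alpha$ with $\lambda=(2\Gamma)^{C_2}$. By (4.2) we can choose $C_2$ so that, at late times,
$$S_1\le S\le s_*,\qquad W(S)\le2\Lambda^2/S_1 .$$
By (4.1), $|y|\le D:=C_0\lambda^{C_0}a_j$ on $K(S)$. To prove the Claim it suffices to derive a contradiction from
$$\Lambda\ge C_3\,\alpha D\log S\tag{4.3}$$
for a large constant $C_3$.

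We work in $Z=\{|z|\le\Lambda\}$ for $2\le s\le S$. Let $q=\langle\Pi X,u\rangle$ and $u_z=u-\Pi u$. We have $h\ge2\Lambda|u_z|$, and $(0,z)$ is an interior point of $K(1)$. Using (2.4) with $x'=(0,z)$, we get
$$0<q\le D,\qquad q\ge\Lambda|u_z|,\qquad F\le4q/s.\tag{4.4}$$

*Step 2: a barrier.* Put $d_i=G_ir_i^2$ and $d=\sum d_i$. The numbers $d_i$ are proportional to $\partial\sigma_k/\partial\kappa_i$, where $\kappa_i=1/r_i$. Hence $d_i\ge c_0d$, with $c_0=c_0(n)>0$, for the $N-k$ smallest principal curvatures. Since $j\ge k+1$, the span of the corresponding directions meets $\mathbb R^j$ nontrivially. Therefore
$$\sum_id_i|\Pi\tau_i|^2\ge c_0d.\tag{4.5}$$
This lets diffusion across the neck absorb diffusion along it.

With $\epsilon=c_0/10$, define
$$\Xi(x)=\big(2-|y|^2/D^2\big)\cosh(\epsilon|z|/D).$$
For $|y|\le D$ and unit vectors $\tau$, its Euclidean derivatives satisfy
$$|\partial\Xi|\le3\,\Xi/D,\qquad\partial^2\Xi(\tau,\tau)\le(5\epsilon-|\Pi\tau|^2)\,\Xi/D^2 .$$
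Evaluate $\Xi$ at $X$, and note that $\nabla_iq=-r_i\langle\tau_i,u_z\rangle+\langle\Pi X,\tau_i\rangle$. By (2.1) and (4.5),
$$Jq=(\alpha-1)F|\Pi u|^2-2\sum G_ir_i|\Pi\tau_i|^2\ge-2\alpha F,$$
$$\Box\,\Xi\ge\Xi\Big(-\frac{3\alpha F}D+\frac{c_0d}{2D^2}\Big),\qquad 2G^{il}\nabla_iq\nabla_l\Xi\le\frac{6\,\Xi}D\big(d|u_z|+\alpha FD\big).$$
Combining these with (4.4) and (4.3),
$$\frac{J(q\Xi)}{q\Xi}\ge-\frac{11\alpha F}q+\Big(\frac{c_0}2-\frac{6D}\Lambda\Big)\frac d{D^2}\ge-\frac{44\alpha}s .$$
Since $\partial_t=-\partial_s$, the function
$$B=\frac{2q\,\Xi\,(S/s)^{44\alpha}}{\cosh(\epsilon\Lambda/D)}$$
satisfies $JB\ge0$. On $|z|=\Lambda$ we have $B\ge2q\ge F$. On $|z|\le\Lambda/2$, (4.3) gives
$$B\le8qS^{44\alpha}e^{-\epsilon\Lambda/(2D)}\le q/S.$$

Apply Lemma 2.2 with $m=4D/s$. We obtain
$$F\le q/S+w\kappa\quad\text{on }\{|z|\le\Lambda/2\},\qquad w(s)=\frac{2\Lambda^2}{S_1}+\frac{16n\alpha D^2}s.\tag{4.6}$$
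By (4.3), $\int_2^{S_1}w\,ds\le3\Lambda^2$.

*Step 3: the central cross-section changes by a bounded factor.* For $e=\pm e_i$ with $i\le k+1$, set
$$g(z,s)=\max\{\langle y,e\rangle:(y,z)\in K(s)\}.$$
This function is smooth, positive and concave in $z$ for $|z|<2\Lambda$. At the maximizing point $X(z,s)$ the normal is $(e,-\partial_zg)/\eta$, where $\eta=(1+|\partial_zg|^2)^{1/2}$. Thus $g=\eta q$ and $\partial_sg=\eta F$.

Let primes denote derivatives in $x_N$. Since $|X'|\ge1$, and every principal curvature is at least $\kappa$,
$$-g''=\eta\,\mathrm{II}(X',X')\ge\eta\kappa .$$
So (4.6) gives $\partial_sg\le g/S-wg''$ for $|z|\le\Lambda/2$.

Choose $\chi\ge0$ supported in $(-\Lambda/2,\Lambda/2)$, with $\int\chi=1$ and $\int|\chi''|\le C\Lambda^{-2}$. Put $M(s)=\int\chi(\zeta)g(\zeta e_N,s)\,d\zeta$. By concavity and positivity, $g(\zeta e_N,s)/g(0,s)\in[1/2,2]$ on the support of $\chi$. Integrating by parts,
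$$\frac{dM}{ds}\le\Big(\frac1S+\frac{Cw}{\Lambda^2}\Big)M .$$
Hence $g(0,S_1)\le Cg(0,2)\le Ca_i$. This constant is independent of $C_1,C_2,C_3$ and $\Gamma$.

*Step 4: contradiction.* By Step 3, Lemma 3.1 applies to $K'=K(S_1)$. Using (2.4) with $x'=0\in K(1)$, we find
$$(c/\rho)^\alpha\le Ca_{k+1}/S_1.$$
By (3.1) for $K(1)$, this gives $S_1\le C_1^\alpha$ for a constant $C_1$. That contradicts the choice of $S_1$ and proves the Claim.

*Step 5: the case $k=1$.* We now know $a_N\le\Gamma a_2$ with $\Gamma=\alpha^C$. The two sides of $K(1)$ are graphs $x_1=\pm g_\pm(z)$ over the ball $\{|z|<a_2\}\subset e_1^\perp$. The functions $g_\pm$ are concave and $0<g_\pm\le Na_1$.

On the ball of half the radius, $|\partial g_\pm|\le Ca_1/a_2$. By the divergence theorem, each graph has a point over that ball with $H\le-\Delta g_\pm\le Ca_1/a_2^2$. Using (3.1), the normals $u_\pm$ at these points satisfy
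$$|u_\pm\mp e_1|\le Ca_1/a_2,\qquad h(u_\pm)\le Ca_1,\qquad F(u_\pm)\le(Ca_1/a_2^2)^\alpha\le(Ca_1/a_2)^\alpha a_1 .$$

Let $S=\lambda^\alpha$, with $\lambda\ge2$ to be chosen, and suppose $a_2/a_1\ge C_4\lambda$ with $C_4$ large. By (2.3), the support function of $K(S)$ still satisfies $h(u_\pm)\le Ca_1$. Parametrize a shortest arc from $u_-$ to $u_+$ by arclength $\zeta\in[-\vartheta,\vartheta]$, where $\pi/4\le\vartheta\le\pi/2$. For $K(S)$,
$$\int_{-\vartheta}^\vartheta(h_{\zeta\zeta}+h)\sin(\vartheta-|\zeta|)\,d\zeta=h(u_+)+h(u_-)-2\cos\vartheta\,h|_{\zeta=0}\le Ca_1 .$$
So some principal radius of $K(S)$ is at most $Ca_1$.

Now (4.2) gives $(c/a_1)^\alpha\le C\Gamma a_2S^{-1/2}$, and (3.1) gives $\lambda\le C_5\Gamma^2$ with $C_5\geq1$. Choosing $\lambda=2C_5\Gamma^2$ yields a contradiction. Hence $a_2\le C\Gamma^2a_1$. ∎

To verify (4.1) we will use the following fact. If a convex body $K'$ contains $\mathcal E$, then
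$$K'\subset C\,\frac{V(K')}{V(\mathcal E)}\,\mathcal E,\tag{4.7}$$
where $V$ denotes volume. This follows by estimating the volume of $\operatorname{conv}(\mathcal E\cup\{x\})$ for $x\in K'$.

## 5. Proof of Theorem 2

Let $k=1$, $\theta=(\alpha_--1)/(4N)$ and $\omega=(1+N\theta)/(1+\alpha_-)<1/2$. Consider the scale-invariant quantity
$$\Theta(t)=\operatorname{diam}(K_t)\,V(K_t)^\theta\,\ell^{-1-N\theta}.$$
By (3.1), $a_2\ge c\ell$ and $a_1\ge c\ell(\ell/a_2)^{1/\alpha}$. Hence $V\ge ca_1a_2^n\ge c\ell^N$, and $c\le\operatorname{diam}K_t/\ell\le C\Theta$.

Choose $t_*$ and $t_i\to T$ such that $\Theta(t_i)\to\limsup_{t\to T}\Theta$ and $\Theta\le4\Theta(t_i)$ on $[t_*,t_i]$. If the upper limit is infinite, take running maxima. If it is finite, take $t_*$ close to $T$.

Rescale at $t_i$. Diameter and volume both increase with $s$, so
$$\operatorname{diam}K(s)\le4s^\omega\operatorname{diam}K(1),\qquad V(K(s))\le Cs^{C/\alpha}V(K(1)).$$
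By (4.7), the times $t_i$ are controlled. Proposition 4.1 and $a_1\le C\ell$ give $\Theta(t_i)\le\alpha^C$ for large $i$.

Thus $\operatorname{diam}K_t\le\alpha^C\ell$ at all late times. It follows that $a_1\ge c\,\alpha^{-C/\alpha}\ell\ge c\ell$. Finally, (2.4) gives $H\le n(2\alpha^C)^{1/\alpha}/\ell\le C/\ell$. ∎

## 6. An inequality of Gage type

In this section $K$ is a smooth strictly convex body, and constants depend only on $n$. Integrals are over $\partial K$ with respect to area unless indicated otherwise.

Let $Q_m=\int E_m$ for $0\le m\le n$, and let $Q_{-1}=NV$. We use the Minkowski formulas
$$\int hE_m=Q_{m-1},\qquad\int uE_m=0.$$
By the Alexandrov–Fenchel inequalities, $Q_m/Q_{m-1}$ is nonincreasing in $m$. By monotonicity of mixed volumes, $Q_m\asymp a_{m+2}\cdots a_N$.

Call $K$ *normalized* if $Q_{k-1}=NV$, and denote this common value by $P$. In that case $\rho\asymp1$, and $\xi:=E_k-1$ satisfies $\int\xi h=0$ for every choice of origin.

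**Lemma 6.1.** *Let $K_i$ be normalized, with $a_N/a_1$ bounded and $\int\xi_+\to0$. Then, up to translations, $K_i$ converges to the unit ball.*

*Proof.* In John coordinates, $h$ is bounded above and below by positive constants. So $\int\xi h=0$ gives $\int|\xi|\to0$. Curvature measures are weakly continuous, so every subsequential limit satisfies $C_{n-k}(K,\cdot)=C_n(K,\cdot)$.

Schneider's theorem [Sch, Theorem 8.5.7] says that a convex body with interior points is a ball if one of its lower curvature measures is proportional to its boundary area measure $C_n$. The normalization forces radius one. ∎

Schneider's theorem was used in a similar way for constrained flows in [AW].

For normalized $K$ define
$$\mathcal D(K)=\frac{a_{k+1}}P\int E_k^\gamma(E_k-1).$$

**Proposition 6.2.** *There are $\gamma_0,c_*,C_*>0$, depending only on $n$, with the following property. Let $\gamma\ge\gamma_0$, and let $K$ be normalized with $a_N\le e^{c_*\gamma}a_{k+1}$. Then either $\mathcal D\ge1$, or*
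$$a_N/a_1\le C_*\quad\text{and}\quad\mathcal D\ge c\int\min(\xi^2,|\xi|).$$
*In particular $\mathcal D\ge0$.*

*Proof.* We distinguish three cases.

*Case 1: $a_N/a_1>C_*$, with $C_*$ large.* Put $m_i=P^{-1}\int x_iu_iE_k$. Then
$$|m_1|\le Na_1Q_k/P\le Ca_1/a_{k+1}.$$
Let $\mathbb B$ be the unit ball and $A=I+\epsilon\, e_N\otimes e_N$. Differentiate the mixed volume identity
$$V(AK[N-k],\mathbb B[k])=\det A\cdot V(K[N-k],A^{-1}\mathbb B[k])$$
at $\epsilon=0$. This gives
$$(N-k)\int x_Nu_NE_k=\int(1-ku_N^2)E_{k-1}.$$
Since $a_N|u_N|\le h$, we have $\int u_N^2E_{k-1}\le Q_{k-2}/a_N\le CPa_k/a_N$. Hence
$$m_N\ge1/n-Ca_k/a_N.$$

One of the ratios $a_1/a_{k+1}$ and $a_k/a_N$ is at most $C_*^{-1/2}$. So $|m_i-1/N|\ge1/(2nN)$ for $i=1$ or $i=N$. For this $i$, let $\psi=h\pm x_iu_i/N$, with the sign of $m_i-1/N$. Since $|x_iu_i|\le Na_i|u_i|\le Nh$, we have $0\le\psi\le2h\le2Na_N$. Using $\int x_iu_i=P/N$,
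$$\int\psi\le2P,\qquad\int\xi\psi=\frac PN\Big|m_i-\frac1N\Big|\ge\frac P{2nN^2}.$$
It follows that, for some $c_1=c_1(n)>0$,
$$\int(\xi-c_1)_+\ge c_1P/a_N.\tag{6.1}$$

The negative part of $E_k^\gamma\xi$ is at most $E_k$, and $Q_k\le CP/a_{k+1}$. So (6.1) yields
$$\mathcal D\ge c_1(1+c_1)^\gamma a_{k+1}/a_N-C.$$
This is at least $1$ if $c_*\le\frac12\log(1+c_1)$ and $\gamma_0$ is large.

*Case 2: $a_N/a_1\le C_*$, and $K$ is at Hausdorff distance more than $\epsilon_0$ from every unit ball.* Here $\epsilon_0=\epsilon_0(n)$ is fixed in Case 3. By Lemma 6.1, (6.1) holds with a possibly smaller $c_1(n)$. We conclude as in Case 1.

*Case 3: $|h-1|\le\epsilon_0$ for some choice of origin.* Put $\bar h=NV/Q_0$, so that $|\bar h-1|\le\epsilon_0$. Let $\delta=-\int\xi=Q_0-Q_k$. The Alexandrov–Fenchel inequalities give $Q_k\le\bar hQ_1$.

We estimate $h$ by $\delta$ using Reilly's formula and a trace inequality, in the spirit of [KM]. Solve $\Delta v=N$ in $K$ with $\partial_\nu v=\bar h$. Reilly's formula and convexity give
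$$\int_K\big((\Delta v)^2-|\partial^2v|^2\big)\ge n\bar h^2Q_1 .$$
The left side equals $n\bar hQ_0-\int_K|\partial^2v-I|^2$. Therefore
$$\int_K|\partial^2v-I|^2\le n\bar h(Q_0-\bar hQ_1)\le C\delta.$$

The trace and Poincaré constants of convex bodies between $\frac12\mathbb B$ and $2\mathbb B$ are uniformly bounded. Apply these inequalities to the vector field $x-\partial v$, whose normal component is $h-\bar h$. We obtain
$$\min_{b\in\mathbb R^N}\int\big(h-\bar h-\langle b,u\rangle\big)^2\le C\delta .$$
The minimizer satisfies $c|b|^2\le\int\langle b,u\rangle^2\le\int(h-\bar h)^2\le C\epsilon_0^2$.

For small $\epsilon_0(n)$, the function $\phi=(h-\langle b,u\rangle)/\bar h-1$ therefore satisfies
$$|\phi|\le\tfrac18,\qquad\int\phi^2\le C_6\delta,\qquad\int\xi\phi=\delta .$$
Consequently
$$\delta\le\int\big(2\xi\phi-\phi^2/C_6\big)\le\int\min\big(C_6\xi^2,|\xi|/4\big).$$
On the other hand, $(E_k^\gamma-1)\xi\ge\frac12\min(\gamma\xi^2,|\xi|)$. For $\gamma\ge4C_6$ we conclude that
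$$\int E_k^\gamma\xi=\int(E_k^\gamma-1)\xi-\delta\ge\frac14\int\min(\gamma\xi^2,|\xi|).\qquad∎$$

## 7. Proof of Theorem 1

Take $\alpha_-=4N$, so that all constants depend only on $n$. Let
$$\mathcal I=Q_{k-1}^{1/(N-k)}V^{-1/N},\qquad\bar E=\frac{Q_{k-1}}{NV}\asymp\rho^{-k}.$$
The ratio $\mathcal I$ is minimized exactly by balls, and
$$\mathcal I^{N(N-k)/k}\asymp V/\rho^N\asymp\prod_{i>k}(a_i/\rho).\tag{7.1}$$
In particular, a bound on $\mathcal I$ bounds $a_N/a_1$.

The body $\hat K_t=\bar E^{1/k}K_t$ is normalized. From $V'=-\int F$ and $Q_{k-1}'=-(N-k)\int FE_k$ we get
$$\frac d{dt}\log\mathcal I=-\frac1{Q_{k-1}}\int F(E_k-\bar E)=-\frac{\bar E^\gamma}{a_{k+1}}\,\mathcal D(\hat K_t).\tag{7.2}$$
By (3.1), $\bar E^\gamma/a_{k+1}\ge c^\alpha/(T-t)$.

Fix $t_*\ge T/2$ and suppose that
$$\mathcal I(t')\le2\,\mathcal I(t)\quad\text{for all }t'\in[t_*,t].\tag{7.3}$$
Rescale at time $t$. Since $K(s)\supset K(1)$, we have $a_{k+1}(s)\ge ca_{k+1}(1)$. So (3.1) gives $\rho(s)\le Cs^{1/\alpha}\rho(1)$. By (7.1) and (7.3), $V(K(s))\le Cs^{N/\alpha}V(K(1))$. By (4.7), $t$ is controlled, with $\omega=1/4$ and $C_0=C_0(n)$.

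Choose $\alpha_0(n)\ge4N$ so that $\alpha\ge\alpha_0$ implies
$$\alpha/n\ge\gamma_0\qquad\text{and}\qquad\alpha^C\le e^{c_*\alpha/n},$$
where $C$ is the constant of Proposition 4.1. Then Proposition 6.2 applies to $\hat K_t$ at every sufficiently late time satisfying (7.3). At all such times $\mathcal I'\le0$.

First take $t_*=T/2$. The running maximum of $\mathcal I$ is then eventually constant, so $\mathcal I_\infty=\limsup_{t\to T}\mathcal I$ is finite.

Next choose $t_*$ so that $\mathcal I\le\frac32\mathcal I_\infty$ on $[t_*,T)$. Then (7.3) holds whenever $\mathcal I(t)\ge\frac34\mathcal I_\infty$. If $\mathcal I$ were below this level at a sufficiently late time, it could never exceed it again, contrary to the definition of $\mathcal I_\infty$. Hence Proposition 6.2 applies at all late times, and $\mathcal I$ is eventually nonincreasing.

Since $\int^T dt/(T-t)=\infty$, (7.2) gives times $t_i\to T$ with $\mathcal D(\hat K_{t_i})\to0$. By Proposition 6.2 and Lemma 6.1, $\hat K_{t_i}$ converges to the unit ball up to translations. So $\mathcal I(t)$ decreases to its value on balls.

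By (7.1) the bodies $\hat K_t$ have bounded eccentricity. Every subsequential limit minimizes $\mathcal I$, and is therefore a ball. Lemma 2.3 completes the proof. ∎

## 8. Proof of Theorem 3

We use a quantity modelled on Andrews' estimate for surfaces [A2]. In this section we work in the normal parametrization, with curvatures $\kappa_1\le\dots\le\kappa_n$. Put
$$E=H/n,\qquad f=\log F,\qquad a=\alpha F/H,\qquad\eta=1-1/\alpha .$$
Then $J=\partial_t-a\Delta-a|\mathrm{II}|^2$. The hypothesis $\alpha\le1+2/n$ gives $\eta(1+\eta)\le2/n$ and $\alpha\le2\le n$.

We claim that $F(1/\kappa_1-1/E)$ stays bounded. Let $b_0$ exceed its initial maximum, and let $\epsilon>0$. Set $U=b_0+\epsilon t+F^\eta$ and $\phi=F/U$. Initially $\phi<\kappa_1$. Suppose there is a first contact point, and let $\mu$ be the multiplicity of $\kappa_1$ there.

By [BCD, Lemma 5], at that point $\nabla_i\mathrm{II}_{pq}=\nabla_i\phi\,\delta_{pq}$ for $p,q\le\mu$, and
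$$\Delta\phi\le\Delta\mathrm{II}_{11}-2\sum_i\sum_{l>\mu}\frac{(\nabla_i\mathrm{II}_{1l})^2}{\kappa_l-\kappa_1}.$$
The Weingarten map satisfies $J\,\mathrm{II}=-(\alpha-1)F\,\mathrm{II}^2+\eta F\,\nabla f\otimes\nabla f$. With the Codazzi equations, this gives
$$J\phi\ge-(\alpha-1)F\phi^2+\eta Ff_1^2+2a\sum_{l>\mu}\frac{\phi_l^2}{\kappa_l-\kappa_1}.\tag{8.1}$$

Let $x=F^\eta/U$, which equals $\kappa_1/E\in(0,1)$ at the contact point. From $JF=0$ we compute $\nabla\phi=\phi(1-\eta x)\nabla f$ and
$$\frac{J\phi}\phi=-\frac\epsilon U-\eta xa|\mathrm{II}|^2+a\,\beta\,|\nabla f|^2,\qquad\beta=\eta x(1+\eta-2\eta x).\tag{8.2}$$
We compare (8.2) with (8.1) divided by $\phi$, term by term.

- Since $|\mathrm{II}|^2\ge H^2/n$, we have $\eta xa|\mathrm{II}|^2\ge(\alpha-1)F\phi$.
- The coefficient of $af_1^2$ in (8.1) is $\eta n/(\alpha x)\ge\eta\ge\beta$.
- For $l>\mu$ we have $\kappa_l-\kappa_1\le nE(1-x)$. So the coefficient of $af_l^2$ is at least
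$$\frac{2x(1-\eta x)^2}{n(1-x)}\ge\eta(1+\eta)x(1-\eta x)\ge\beta.$$
- For $2\le l\le\mu$, the Codazzi equations give $\phi_l=\nabla_1\mathrm{II}_{1l}=0$, so $f_l=0$.

Thus (8.1) contradicts (8.2), and the claim follows.

Hence $E-\kappa_1\le b_0E^{2-\alpha}$. By Theorem 2, the bodies $K_t/\ell$ have inradius bounded below and diameter bounded above. Their trace-free second fundamental forms satisfy $|\mathrm{II}^\circ|=O(\ell^{\alpha-1})\to0$.

We finish with the argument of [DT]. On these hypersurfaces solve $\Delta\psi=E-E_{\rm av}$, where $E_{\rm av}$ is the mean of $E$. The Codazzi equations give $\operatorname{div}\mathrm{II}^\circ=(n-1)\nabla E$. Since $\operatorname{Ric}\ge0$, Bochner's formula gives $\|\nabla^2\psi\|_2\le\|\Delta\psi\|_2$. Therefore
$$(n-1)\|E-E_{\rm av}\|_2^2=\int\langle\mathrm{II}^\circ,\nabla^2\psi\rangle\le\|\mathrm{II}^\circ\|_2\,\|E-E_{\rm av}\|_2 .$$
So $\|E-E_{\rm av}\|_2\to0$. Since $\bar E=\int hE/\int h$, also $\bar E-E_{\rm av}\to0$. Lemmas 6.1 and 2.3 complete the proof. ∎
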